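\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=30mm]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Rohrlich-type divisor sums and the $\cL$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

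\begin{abstract}
We evaluate the $p$-adic Rohrlich-type divisor sums of every newform of weight $k$ on a Shimura curve whose discriminant is divisible by $p$, with an error $O(\log k)$. The answer depends on a single number, the valuation of the $\cL$-invariant. There are four applications: (1) a formula for this valuation, suitably truncated, as a number of zeros, (2) the limit distribution of the zeros on the Berkovich curve, (3) the non-vanishing of the $\cL$-invariant for all but $O(\log k)$ of these newforms in each weight, and (4) a bound for the number of zeros at CM points.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a modular form of weight $k$ and $\phi$ a function on the modular curve. Following Jeon--Kang--Kim--Matsusaka~\cite{JKKM}, we call $\sum_z \ord_z(f)\phi(z)/\omega_z$ a Rohrlich-type divisor sum. Here and below, $\omega_z$ is the order of the stabilizer of $z$. The first examples are Rohrlich's modular Jensen formula~\cite{Roh} and the formula of Bruinier--Kohnen--Ono~\cite{BKO}. The main theorem of~\cite{JKKM} contains both. It converts a divisor sum into boundary terms and an integral of $\log\|f\|$, where $\|f\|$ is the pointwise Petersson norm.

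To evaluate such a sum for a given form, one still has to know the size of $\log\|f\|$. For Hecke eigenforms, Rudnick~\cite{Rud} and Holowinsky--Soundararajan~\cite{HS} obtained the following.

\begin{theorem*}
Let $\phi$ be a compactly supported continuous function on $\SL_2(\Z)\backslash\mathbb H$. For Hecke cusp forms $f$ of weight $k\to\infty$,
\[
\sum_{z\in\SL_2(\Z)\backslash\mathbb H}\frac{\ord_z(f)}{\omega_z}\phi(z)=\frac{k}{4\pi}\int_{\SL_2(\Z)\backslash\mathbb H}\phi\,\frac{dx\,dy}{y^2}+o(k).
\]
\end{theorem*}

For smooth $\phi$, Lester--Matom\"aki--Radziwi\l\l~\cite{LMR} save a small power of $\log k$ in the error term, and a power of $k$ under the generalized Lindel\"of hypothesis.

We solve the corresponding problem at a prime where a Shimura curve has $p$-adic uniformization. The error term turns out to be $O(\log k)$. The main term is no longer the same for all eigenforms: it is governed by the $\cL$-invariant of the exceptional zero conjecture of Mazur--Tate--Teitelbaum~\cite{MTT}.

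Let $\Omega\coloneqq\C_p\setminus\Q_p$, let $\cT$ be the Bruhat--Tits tree with edges of length $1$, and let $\red\colon\Omega\to\cT$ be the reduction map (see~\cite{DT}). We write $\cT_0$ for the set of vertices and $\cT_{1/2}$ for the set of midpoints of edges. Fix a discrete cocompact subgroup $\Gamma\subset\PGL_2(\Q_p)$ containing an element whose determinant has odd valuation. An \emph{$\cL$-eigenform} is a rigid analytic modular form on $\Gamma$ whose Eichler integral is itself modular when it is computed with the branch $\log p=-\cL$ (Definition~\ref{def:L}). By Teitelbaum~\cite{Tei}, every newform on a Shimura curve of discriminant divisible by $p$ is an $\cL$-eigenform, with $\cL$ its $\cL$-invariant (Example~\ref{ex}). Put
\[
\mu\coloneqq\frac{p-1}{p+1}\cdot\frac{k-2}{2},\qquad \lambda\coloneqq\min\bigl\{\max\{-\ord_p\cL,\,0\},\ \mu\bigr\}.
\]

\begin{theorem}\label{thm:main}
Let $f$ be an $\cL$-eigenform of even weight $k\ge4$ on $\Gamma$.
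\begin{enumerate}
\item For every $\Gamma$-invariant continuous piecewise affine function $\phi$ on $\cT$,
\begin{multline*}
\sum_{z\in\Gamma\backslash\Omega}\frac{\ord_z(f)}{\omega_z}\phi(\red z)
=\Bigl(\frac{(p-1)k}{2}-(p+1)\lambda\Bigr)\sum_{x\in\Gamma\backslash\cT_0}\frac{\phi(x)}{\omega_x}\\
+2\lambda\sum_{x\in\Gamma\backslash\cT_{1/2}}\frac{\phi(x)}{\omega_x}+O_{\Gamma,\phi}(\log k).
\end{multline*}
\item Every closed disc $D\subset\Omega$ contains $O_{\Gamma,D}(\log k)$ zeros of $f$, counted with multiplicity.
\end{enumerate}
\end{theorem}

The constant $\mu$ has appeared before. Bergdall--Pollack~\cite{BP} conjectured that $-\ord_p\cL/\mu$ equidistributes on $[0,1]$ as $f$ runs through the newforms of large weight, and An~\cite{An} proved this under hypotheses on the residual representation. Those works do not concern zeros. The closest results on $p$-adic distribution are those of Herrero--Menares--Rivera-Letelier~\cite{HMR} for CM points and Hecke orbits. Theorem~\ref{thm:main} says nothing about the complex position of the zeros, and it does not determine $-\ord_p\cL$ when this number lies outside $[0,\mu]$.

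The proof uses no Hecke operators. Near a vertex, the Eichler integral is very close to a Hermite--Pad\'e form in $p$ logarithms. Modularity forces this form to vanish approximately along the $p+1$ adjacent edges, to exactly the largest total order that a Wronskian permits. Hence all the upper bounds involved are sharp. The Wronskian argument is modeled on the zero estimates of Siegel and Shidlovskii~\cite{Shi}, and its $p$-adic losses are controlled by an inequality of Dwork--Robba~\cite{DR}. Section~\ref{sec:prelim} contains these local estimates, Section~\ref{sec:proof} the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:app} the applications.

\section{Logarithmic primitives}\label{sec:prelim}

We write $k=2r+2$ and $n=2r$, so that $r-\mu=n/(p+1)$, and we normalize $|p|=1/p$. The notation $X\lesssim Y$ means that $X\le k^CY$ for all large $k$. The exponent $C$ and the threshold for $k$ may depend on $p$, on $\Gamma$, and on the exponents in the hypotheses of the statement being proved, but on nothing else.

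\subsection{Charts and Jensen's formula}

For even $m$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, put $(h|_m\gamma)(z)\coloneqq\det(\gamma)^{m/2}(cz+d)^{-m}h(\gamma z)$. Let $\Sigma\coloneqq\{0,\dots,p-1,\infty\}$ and
\[
\kappa_a(t)\coloneqq a+t\quad(a\neq\infty),\qquad \kappa_\infty(t)\coloneqq1/t,\qquad w(t)\coloneqq p/t.
\]
The standard edge consists of points $x_s$ with $0\le s\le1$. The fiber of $\red$ over $x_s$ is the circle $|z|=p^{-s}$ when $0<s<1$. The inverse images of $x_0$ and of its open star are
\[
\cA\coloneqq\{z:|z-a|=1\ (0\le a<p)\},\qquad \mathcal U\coloneqq\{z:|z|<p,\ |z-a|>1/p\ (0\le a<p)\}.
\]
We regard $\gamma\in\PGL_2(\Q_p)$ as a \emph{chart} on the oriented edge $s\mapsto\gamma x_s$, with origin $\gamma x_0$. The charts $\gamma\kappa_a$ give the $p+1$ edges with the same origin, and $\gamma w$ gives the reversed edge.

For a nonzero rigid analytic function $f$ on $\Omega$, we expand on $1/p<|t|<1$ and define
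\[
(f|_k\gamma)(t)=t^{-r-1}\sum_{i\in\Z}a_i(\gamma)t^i,\qquad \|f\|_{\gamma x_s}\coloneqq\sup_i|a_i(\gamma)|p^{-is}\quad(0\le s\le1).
\]
This is the usual invariant norm of $f\,dz^{k/2}$, and it depends only on the point $\gamma x_s$. For $s=0$ it equals $\sup_{\cA}|(f|_k\gamma)|$. The function $u(x)\coloneqq\log_p\|f\|_x$, with the real logarithm to base $p$, is continuous and piecewise affine. Let $\Delta u(x)$ be the sum of its outgoing slopes at $x$.

\begin{lemma}\label{lem:Jensen}
The number of zeros of $f$ in $\red^{-1}(x)$ is $\Delta u(x)$ if $x\notin\cT_0$, and $\Delta u(x)+(p-1)k/2$ if $x\in\cT_0$.
\end{lemma}

\begin{proof}
Inside an edge this is the Newton polygon. On an affinoid neighborhood of $\cA$, the function $f$ is a rational function times $1+h$ with $|h|<1$. For $f=1$, the outgoing slopes at $x_0$ are $-k/2$ in $p$ directions and $k/2$ in one. A factor $z-\zeta$ adds $1$ to their sum if $\zeta\in\cA$, and $0$ otherwise.
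\end{proof}

\subsection{$\cL$-eigenforms}

Let $V$ be the space of polynomials over $\C_p$ of degree at most $n$. Given $\cL\in\C_p$, let $\log$ denote the branch of the $p$-adic logarithm with $\log p=-\cL$. (In error terms, $\log k$ is the real logarithm.) A \emph{primitive} of $f$ is a function $F$ on $\Omega$ such that, for every $\gamma$,
\begin{equation}\label{eq:shape}
(F|_{-n}\gamma)(z)=H(z)+\sum_{a=0}^{p-1}P_a(z)\log(z-a)\qquad(z\in\mathcal U)
\end{equation}
with $H$ rigid analytic and $P_a\in V$, and such that $F^{(n+1)}/n!=f$. These are Breuil's log-rigid functions~\cite{Bre}. The Coleman integral $\int^z f(x)(z-x)^n\,dx$ is a primitive, and by Bol's identity $F|_{-n}\gamma$ is a primitive of $f|_k\gamma$.

\begin{definition}\label{def:L}
A nonzero rigid analytic function $f$ on $\Omega$ is an \emph{$\cL$-eigenform} of weight $k$ on $\Gamma$ if it has a primitive $F$ with $F|_{-n}\gamma=\chi(\gamma)F$ for all $\gamma\in\Gamma$, where $\chi\colon\Gamma\to\{\pm1\}$ is a character.
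\end{definition}

\begin{example}\label{ex}
Let $N=pN^-N^+$ with pairwise coprime factors, where $N^-$ is a product of an odd number of distinct primes. Let $R$ be an Eichler $\Z[1/p]$-order of level $N^+$ in the definite quaternion algebra of discriminant $N^-$, and let $\Gamma=R^\times/\Z[1/p]^\times$. The elements whose determinant has even valuation form a subgroup $\Gamma^+$ of index two. By Cherednik--Drinfeld, $\Gamma^+\backslash\Omega$ is the Shimura curve of discriminant $pN^-$ and level $N^+$ over $\C_p$.

The Jacquet--Langlands correspondence attaches to a newform in $S_k(\Gamma_0(N))$ a rigid analytic $f$ with $f|_k\gamma=\chi(\gamma)f$, for a character $\chi$ of $\Gamma/\Gamma^+$. If $F$ is a primitive of $f$, the class of $\gamma\mapsto F|_{-n}\gamma-F$ in $H^1(\Gamma^+,V)$ is the Coleman class of $f$ plus $\log p$ times its Schneider class. Teitelbaum~\cite{Tei} showed that the Coleman class is a multiple of the Schneider class, and defined the $\cL$-invariant as their ratio. For this value of $\cL$ we can therefore choose $F$ to be $\Gamma^+$-invariant. After projecting to the $\chi$-component, we see that $f$ is an $\cL$-eigenform. Teitelbaum's invariant agrees with that of Fontaine--Mazur by Iovita--Spie\ss~\cite{IS}. Sign conventions vary, but only $|\cL|$ matters below.
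\end{example}

On the standard annulus we write
\[
(F|_{-n}\gamma)(t)=t^r\sum_{i\in\Z}b_it^i+t^r\log t\sum_{|i|\le r}c_it^i,
\]
omitting $\gamma$ from $a_i,b_i,c_i$ when it is clear. The operator $\frac1{n!}(d/dt)^{n+1}$ sends $t^j$ to $(n+1)\binom{j}{n+1}t^{j-n-1}$. For $0\le j\le n$, it sends $t^j\log t$ to $(-1)^j\binom nj^{-1}t^{j-n-1}$. Since $m\binom lm$ divides $\operatorname{lcm}(1,\dots,l)$, we get
\begin{equation}\label{eq:abc}
|c_i|\le|a_i|\le k|c_i|\quad(|i|\le r),\qquad |b_i|\le(|i|+r)|a_i|\quad(|i|>r).
\end{equation}
Let $b'_i,c'_i$ be the coefficients in the reversed chart $\gamma w$. Substituting $p/t$ for $t$ gives
\begin{equation}\label{eq:rev}
|c_i|=p^i|c'_{-i}|,\qquad |b_i-\cL c_i|=p^i|b'_{-i}|\qquad(|i|\le r).
\end{equation}
This is the only place where $\cL$ enters the estimates.

\subsection{Auxiliary estimates using Wronskians}

We write $\|h\|$ for the Gauss norm of a rational function, and $\|\sum h_jt^j\|_\rho\coloneqq\sup|h_j|\rho^j$. For $P\in V$ and $a\in\Sigma$, put $\|P\|_{a,\rho}\coloneqq\|P|_{-n}\kappa_a\|_\rho$. For $\zeta\in\cA$, put $\|h\|_{\zeta,\rho}\coloneqq\|h(\zeta+t)\|_\rho$. Finally, $h^{[j]}\coloneqq h^{(j)}/j!$. The first lemma is a form of the Dwork--Robba inequality~\cite{DR}.

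\begin{lemma}\label{lem:DR}
Let $y_0,\dots,y_e$ be linearly independent meromorphic functions on the open unit disc, and let $0\le s_0,\dots,s_e\le k$ be integers. Then
\[
\limsup_{\rho\to1}\frac{\|\det(y_i^{[s_l]})\|_\rho}{\|\Wr(y_0,\dots,y_e)\|_\rho}\le k^{e(e+1)/2}.
\]
\end{lemma}

\begin{proof}
The case $e=0$ is the inequality $\|y^{[s]}/y\|_\rho\le\rho^{-s}$. By this inequality and Leibniz' rule, we may divide all the $y_i$ by $y_0$ and assume $y_0=1$. A nonzero determinant then has one index, say $s_0$, equal to $0$. It equals $\det((y_i')^{[s_l-1]})_{i,l\ge1}/(s_1\cdots s_e)$, while the Wronskian equals $\Wr(y_1',\dots,y_e')$. Since $|s_1\cdots s_e|\ge k^{-e}$, induction applies.
\end{proof}

Put $l_a\coloneqq z-a$ and $l_\infty\coloneqq1$. By a \emph{logarithmic form} we mean a function
\[
G=Q+\sum_{a\in\Sigma}P_a\log l_a,\qquad Q,P_a\in V,\quad\sum_{a\in\Sigma}P_a=0.
\]
On $0<|t|<1$ we have $G|_{-n}\kappa_a=B_a+(P_a|_{-n}\kappa_a)\log t$ with a power series $B_a$. Expanding the other logarithms shows that
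\begin{equation}\label{eq:BQ}
\bigl|\mathrm{Coeff}_{t^j}(B_a-Q|_{-n}\kappa_a)\bigr|\le\max\{1,j\}\max_{b\in\Sigma}\|P_b\|.
\end{equation}
The function $g\coloneqq G^{(n+1)}/n!$ is rational, and its partial fraction expansion gives
\begin{equation}\label{eq:gP}
\max_a\|P_a\|\le\|g\|\le k\max_a\|P_a\|.
\end{equation}
We set
\[
N_a(\rho)\coloneqq\max\{\|B_a\|_\rho,\|P_a\|_{a,\rho}\},\qquad \Pi(\rho)\coloneqq\prod_{a\in\Sigma}N_a(\rho)\prod_{P_a\neq0}\frac{\|P_a\|_{a,\rho}}{\|P_a\|}.
\]

\begin{lemma}\label{lem:Wr}
Suppose that exactly $m>0$ of the $P_a$ are nonzero, and let $p^{-1/2}\le\rho<1$. Let $\zeta\in\cA$, and let $T\in V$ be the Taylor polynomial of $G$ at $\zeta$. Then
\[
\Pi(\rho)\gtrsim\rho^{nm}\|g\|^{p+1},\qquad \|G-T\|_{\zeta,\rho}\,\Pi(\rho)\gtrsim\rho^{n(m+1)}\|g\|^{p+2}.
\]
\end{lemma}

\begin{proof}
Let $R_1,\dots,R_e$ be an orthonormal basis of the span of the $P_a$, so that $e\le m-1$. Put $W\coloneqq\Wr(G,R_1,\dots,R_e)$. Column operations remove the logarithms, so $W$ is a rational function, with poles of order at most $e$ at the finite points of $\Sigma$. The Wronskian of $e+1$ functions of weight $-n$ has weight $-(e+1)(n-e)$, so the same argument applies in the coordinate $1/z$. Hence $\Phi\coloneqq W\prod_al_a^e$ is a polynomial of degree at most
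\[
d\coloneqq(e+1)(n-e)+(p+1)e\le n(e+1)+O(1).
\]

We first bound $\Phi$ from below. By orthonormality there are $s_1,\dots,s_e\le n$ such that $\det(R_i^{[s_l]})$ has a unit as its constant term. Take $s_0=n+1$ and apply Lemma~\ref{lem:DR} to $G,R_1,\dots,R_e$ on a residue disc of $\cA$. The determinant there is $\det(R_i^{[s_l]})\,g/(n+1)$. Therefore $\|\Phi\|=\|W\|\gtrsim\|g\|$.

Next we bound $\Phi$ near $a\in\Sigma$, using $t^d\Phi(1/t)$ when $a=\infty$. A change of orthonormal basis multiplies $W$ by a unit. So if $P_a\ne0$, we may assume that $R_1$ is proportional to $P_a$. Expanding the determinant in the coordinate $t$, after removing $\log t$, gives
\[
\|\Phi\|_{a,\rho}\le\rho^{-e(e+1)/2}N_a(\rho)\|R_1\|_{a,\rho}.
\]
Thus $\prod_a\|\Phi\|_{a,\rho}\lesssim\Pi(\rho)$.

Now factor $\Phi$, as a binary form of degree $d$, into a constant and $d$ linear forms of norm $1$. Each linear form has local norm at least $\rho$ at every $a$, and local norm $1$ in all residue classes but one. Hence $\prod_a\|\Phi\|_{a,\rho}\ge\rho^d\|\Phi\|^{p+1}$, which proves the first inequality.

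For the second, adjoin $T$ to the span, so that $e\le m$, and adjoin $\zeta$ to $\Sigma$. At $\zeta$ we replace $G$ by $G-T$ in the Wronskian and obtain $\|\Phi\|_{\zeta,\rho}\lesssim\|G-T\|_{\zeta,\rho}$. The rest is unchanged.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $0\le\lambda\le\mu$. Suppose that $\max_a\|P_a\|\gtrsim1$ and that
\begin{equation}\label{eq:hyp}
\|P_a\|_{a,\rho}\lesssim\rho^{r+\lambda},\qquad N_a(\rho)\lesssim\rho^{r-\lambda}\qquad(a\in\Sigma,\ p^{-1/2}\le\rho\le p^{-1/k}).
\end{equation}
Then both inequalities in \eqref{eq:hyp} also hold with $\gtrsim$. Moreover, $\|g\|_{\zeta,p^{-1/4}}\gtrsim1$ for all $\zeta\in\cA$.
\end{lemma}

\begin{proof}
We first show that $\|P_a\|\gtrsim1$ for every $a$. Suppose that this is known for $a$ in a set $S$ with $m$ elements, $1\le m\le p$. Suppose also that $\|P_b\|\le k^{-A}$ for all $b\notin S$, where $A$ is a large constant. Choose $a_0\in S$ and put
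\[
\widetilde G\coloneqq G-\sum_{b\notin S}P_b\log(l_b/l_{a_0}),\qquad\rho\coloneqq k^{-A/n}.
\]
For large $k$, this $\rho$ lies in the range of \eqref{eq:hyp}. The polynomials $\widetilde P_a$ vanish outside $S$, and on $S$ they have the same norms as the $P_a$. By \eqref{eq:BQ}, the local data of $G-\widetilde G$ at radius $\rho$ have norm at most $k^{1-A}=k\rho^n$. So $\widetilde G$ satisfies \eqref{eq:hyp} at this radius, with exponents independent of $A$. Lemma~\ref{lem:Wr} and \eqref{eq:gP} for $\widetilde G$ give
\[
\rho^{nm}\lesssim\rho^{(p+1)(r-\lambda)+m(r+\lambda)}=\rho^{nm+(p+1-m)(r-\lambda)}\le\rho^{nm}k^{-A/(p+1)}.
\]
This is false for large $A$. Hence $S$ can be enlarged, and after at most $p$ steps $S=\Sigma$.

Lemma~\ref{lem:Wr} for $G$ now gives $\prod_aN_a(\rho)\|P_a\|_{a,\rho}\gtrsim\rho^{n(p+1)}$. The right-hand side is the product of the upper bounds in \eqref{eq:hyp}, so each of them is sharp.

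Finally take $\rho=p^{-1/2}$. The second inequality of Lemma~\ref{lem:Wr} gives $\|G-T\|_{\zeta,\rho}\gtrsim\rho^n$. Writing $g(\zeta+t)=\sum g_jt^j$ and integrating term by term, we also have
\[
\|G-T\|_{\zeta,\rho}\le\rho^n\sup_j\,(j+k)|g_j|p^{-j/2}\lesssim\rho^n\|g\|_{\zeta,p^{-1/4}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For bounded $k$, the number of zeros modulo $\Gamma$ is bounded, so we assume that $k$ is large. Let $F$ be as in Definition~\ref{def:L}. Scale $f$ so that $\max_x\|f\|_x=1$. By convexity the maximum is attained at a vertex, and in every chart
\begin{equation}\label{eq:triv}
|a_i|\le\min\{1,p^i\}.
\end{equation}
Let $\delta(x)$ be the distance from $x\in\cT$ to $\cT_0$. Our goal is the estimate
\begin{equation}\label{eq:goal}
\log_p\|f\|_x=-\lambda\delta(x)+O(\log k).
\end{equation}
We put $M\coloneqq\max\{1,|\cL|\}p^{-\lambda}$. Thus $M\ge1$, and $M>1$ only if $\lambda=\mu$.

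\subsection{Along edges}

Let $\gamma$ be a chart with origin $v$. In \eqref{eq:shape}, take the Mittag-Leffler decomposition $H=Q+\sum_{a\in\Sigma}E_a$. Here $Q\in V$, the series $E_\infty$ contains the powers $z^j$ with $j>n$, and for finite $a$ the series $E_a$ contains the negative powers of $z-a$. We attach to $\gamma$ the logarithmic form $G\coloneqq F|_{-n}\gamma-\sum_aE_a$.

The coefficients of $E_a$ are, up to sign, the $b_i(\gamma\kappa_a)$ with $i<-r$. By \eqref{eq:abc} and \eqref{eq:triv}, they have absolute value at most $kp^{-r}$. In the coordinate at any other point of $\Sigma$, the function $E_a$ becomes a power series whose coefficients obey the same bound. Therefore $P_a|_{-n}\kappa_a=t^r\sum_ic_i(\gamma\kappa_a)t^i$ and
\begin{equation}\label{eq:trunc}
\bigl|\mathrm{Coeff}_{t^j}(B_a)-b_{j-r}(\gamma\kappa_a)\bigr|\le kp^{-r}\quad(j\ge0),\qquad\sup_{\cA}\bigl|f|_k\gamma-g\bigr|\le kp^{-r}.
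\end{equation}
In particular $\|P_a\|\le\|f\|_v$. Writing $Q|_{-n}\kappa_a=\sum_jQ_{a,j}t^j$, we deduce from \eqref{eq:BQ} that
\begin{equation}\label{eq:Qb}
|Q_{a,j}-b_{j-r}(\gamma\kappa_a)|\le k\max\{\|f\|_v,p^{-r}\}\le k\qquad(0\le j\le n).
\end{equation}
A nonzero binary form of degree $n$ over the residue field has only $n$ zeros. So for integers $m_a\ge0$,
\begin{equation}\label{eq:interp}
\|Q\|=\max_{a\in\Sigma}\max_{j<m_a}|Q_{a,j}|\qquad\text{if }\sum_am_a>n.
\end{equation}

\begin{lemma}\label{lem:upper}
In every chart with origin $v$, we have
\begin{align}
|b_i|&\le kM\min\{1,p^{i+\lambda}\}&&(|i|\le r),\label{eq:b1}\\
|b_i|&\le k\max\{\|f\|_v,Mp^{\lambda-\mu}\}&&(|i|\le r).\label{eq:b2}
\end{align}
Moreover, for $0\le s\le1$ and $\sigma\coloneqq\min\{s,1-s\}$,
\begin{equation}\label{eq:a}
|a_i|p^{-is}\le k^2\begin{cases}p^{-\lambda s-|i-\lambda|\sigma}&\text{if }i\ge0,\\ p^{-\lambda(1-s)-|i+\lambda|\sigma}&\text{if }i<0.\end{cases}
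\end{equation}
In particular $\|f\|_x\le k^2p^{-\lambda\delta(x)}$ for all $x$.
\end{lemma}

\begin{proof}
Let $\beta$ be the supremum of $|b_i(\gamma)|$ over all charts $\gamma$ and all $|i|\le r$. To see that it is finite, fix $\zeta\in\cA$. The first $n+1$ Taylor coefficients of $F|_{-n}\gamma$ at $\zeta$ are continuous in $\gamma$, and they are bounded because $\Gamma$ is cocompact. Those of $F|_{-n}\gamma-Q$ are bounded by the estimates above. So $\|Q\|$ is bounded, and $\beta<\infty$ by \eqref{eq:Qb}.

By \eqref{eq:rev}, we have $|b_i|\le p^i\max\{\beta,|\cL|\}$. Apply \eqref{eq:interp} with all $m_a=\lfloor r-\mu\rfloor+1$. Only indices $i=j-r\le-\mu$ occur there. Using \eqref{eq:Qb} twice, we obtain for all $|i|\le r$
\[
|b_i|\le\max\bigl\{k\|f\|_v,\ kp^{-r},\ p^{-\mu}\beta,\ p^{-\mu}|\cL|\bigr\}.
\]
Taking the supremum gives $\beta\le kM$. Since $|\cL|\le Mp^\lambda$, both \eqref{eq:b1} and \eqref{eq:b2} follow.

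By \eqref{eq:rev} again, $|\cL c_i|\le kM\max\{1,p^i\}$. If $|\cL|\ge1$, this gives $|a_i|\le k^2p^{-\lambda}\max\{1,p^i\}$ for $|i|\le r$. If $|\cL|<1$ or $|i|>r$, the same bound follows from \eqref{eq:triv}. Combining it with \eqref{eq:triv} proves \eqref{eq:a}.
\end{proof}

\subsection{At vertices}

It remains to prove that, in every chart,
\begin{equation}\label{eq:lower}
\|f\|_{\gamma x_s}\gtrsim p^{-\lambda s}\qquad(0\le s\le1/2).
\end{equation}
We start at a vertex of norm $1$ and move outward. We shall use the following consequence of \eqref{eq:rev}, in which $v'=\gamma x_1$:
\begin{equation}\label{eq:step}
\max\{|b_i|,|c_i|\}\le p^i\max\bigl\{|b'_{-i}|,\ Mp^\lambda\|f\|_{v'}\bigr\}\qquad(|i|\le r).
\end{equation}

\begin{lemma}\label{lem:small}
Suppose that $M\lesssim1$ and $\|f\|_v\gtrsim1$. Then, in every chart $\gamma$ with origin $v$, the bound \eqref{eq:lower} holds and $\|f|_k\gamma\|_{\zeta,p^{-1/4}}\gtrsim1$ for all $\zeta\in\cA$. Moreover $\|f\|_{v'}\gtrsim1$ for every neighbor $v'$ of $v$.
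\end{lemma}

\begin{proof}
We check the hypotheses of Lemma~\ref{lem:rigid} for $G$. By \eqref{eq:trunc} and \eqref{eq:gP}, we have $\max_a\|P_a\|\gtrsim1$. The bound for $P_a$ in \eqref{eq:hyp} follows from \eqref{eq:a}. The terms of $B_a$ of degree $j\le n$ are $\lesssim\rho^{r-\lambda}$ by \eqref{eq:trunc} and \eqref{eq:b1}. Those of degree $j>n$ are at most $j\rho^j\le\rho^r\cdot j\rho^{j/2}\lesssim\rho^r$ by \eqref{eq:BQ}.

Lemma~\ref{lem:rigid} now gives $\max_i|c_i|p^{-is}\gtrsim p^{-\lambda s}$ for $1/k\le s\le1/2$. On $0\le s\le1/k$, both sides vary by a factor of at most $p$. This proves \eqref{eq:lower}. The bound at $\zeta$ follows from the same lemma and \eqref{eq:trunc}.

The lemma also gives $N_0(\rho)\gtrsim\rho^{r-\lambda}$ for $\rho=p^{-1/2}$. The terms of degree $j>n$ and the error in \eqref{eq:trunc} are $\lesssim\rho^n$, which is negligible. So for some $|i|\le r$,
\[
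p^{\lambda/2}\lesssim\max\{|b_i|,|c_i|\}\,p^{-i/2}\lesssim p^{\lambda/2-|i+\lambda|/2},
\]
where the upper bound comes from \eqref{eq:b1} and \eqref{eq:triv}. Hence $i=-\lambda+O(\log k)$ and $\max\{|b_i|,|c_i|\}\gtrsim1$. We insert this in \eqref{eq:step} and bound $b'_{-i}$ by \eqref{eq:b2}. The result is $1\lesssim\max\{\|f\|_{v'},p^{-\mu}\}$, and so $\|f\|_{v'}\gtrsim1$.
\end{proof}

\begin{lemma}\label{lem:large}
Suppose that $M>1$ and $\|f\|_v\gtrsim1$. Then \eqref{eq:lower} holds in every chart with origin $v$. Moreover, there is a constant $C$, depending only on $p$ and the exponent in the hypothesis, with the following property. If $M>k^{C+1}$, then $\|f\|_{v''}\gtrsim1$ for every vertex $v''$ at distance two from $v$.
\end{lemma}

\begin{proof}
Here $\lambda=\mu$ and $|\cL|=Mp^\mu$. By Lemma~\ref{lem:Jensen}, the function $u$ is convex on edges and $\Delta u(v)\ge-(p+1)\mu-(p-1)$. Therefore
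\[
\sum_{a\in\Sigma}u(\gamma\kappa_ax_s)\ge-(p+1)\mu s-O(\log k).
\]
For $s\le1/2$, each summand is at most $-\mu s+O(\log k)$. This proves \eqref{eq:lower}.

Compare \eqref{eq:lower} with \eqref{eq:a} at $s=1/4$. We find an index $i=\mu+O(\log k)$ with $|c_i|\gtrsim1$. Then $|\cL c_i|>kM\ge|b_i|$, and \eqref{eq:rev} gives $|b'_{-i}|\ge k^{-C}M$ for some constant $C$. Assume that $M>k^{C+1}$, and let $Q$ now be the polynomial attached to the chart $\gamma w$. By \eqref{eq:Qb}, we have $\|Q\|\ge k^{-C}M>k$.

Fix $a\in\Sigma$ and put $J\coloneqq\lceil(C+2)\log_pk\rceil$. We apply \eqref{eq:interp} with
\[
m_a=\lfloor r-\mu\rfloor+pJ+p+2,\qquad m_b=\lfloor r-\mu\rfloor-J\quad(b\ne a).
\]
For $b\ne a$ and $j<m_b$, the bounds \eqref{eq:Qb} and \eqref{eq:b1} give $|Q_{b,j}|\le\max\{k,kMp^{-J}\}<\|Q\|$. So the maximum is attained at $a$. In the chart $\gamma w\kappa_a$, there is therefore an index $i\le-\mu+O(\log k)$ with $i\ge-r$ and $|b_i|\gtrsim M$. Let $v''$ be the far end of this edge. Then \eqref{eq:step} and \eqref{eq:b1} give $M\lesssim M\max\{p^{-\mu},\|f\|_{v''}\}$, as required.
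\end{proof}

By our assumption on $\Gamma$, there are vertices of norm $1$ in both parity classes. Hence every vertex is joined to one of them by a path of even length, bounded in terms of $\Gamma$. Iterating Lemma~\ref{lem:large} along these paths gives a constant $C_0$ such that \eqref{eq:lower} holds in all charts whenever $M>k^{C_0}$. If $M\le k^{C_0}$, we iterate Lemma~\ref{lem:small} instead. This proves \eqref{eq:goal}.

Now let $\psi$ be a compactly supported continuous piecewise affine function on $\cT$. We have $\sum\psi\,\Delta(u+\lambda\delta)=\sum(u+\lambda\delta)\Delta\psi=O(\log k)$. Also $\Delta\delta$ equals $p+1$ on $\cT_0$, equals $-2$ on $\cT_{1/2}$, and vanishes elsewhere. By Lemma~\ref{lem:Jensen},
\begin{equation}\label{eq:local}
\sum_{z\in\Omega}\ord_z(f)\psi(\red z)=\Bigl(\frac{(p-1)k}2-(p+1)\lambda\Bigr)\sum_{\cT_0}\psi+2\lambda\sum_{\cT_{1/2}}\psi+O_{\Gamma,\psi}(\log k).
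\end{equation}
Every $\phi$ in Theorem~\ref{thm:main} has the form $\sum_{\gamma\in\Gamma}\psi\circ\gamma$, with $\psi$ a finite combination of hat functions for a $\Gamma$-invariant subdivision of $\cT$. This proves (1).

\subsection{In residue discs}

A closed disc $D\subset\Omega$ lies over a single point $x\in\cT$. In a suitable chart it is $|t-\zeta|\le\rho|\zeta|$ with $\rho<1$, and we may enlarge it so that $\rho\ge p^{-1/4}$. If a function $h$ on the open disc $|t-\zeta|<|\zeta|$ has $Z$ zeros in $D$, then
\begin{equation}\label{eq:Schwarz}
\sup_D|h|\le\rho^Z\sup|h|.
\end{equation}

If $x\notin\cT_0\cup\cT_{1/2}$, then \eqref{eq:local} with a small hat function shows that the whole fiber over $x$ contains $O(\log k)$ zeros. The same is true if $x\in\cT_0$ and $\lambda=\mu$, or if $x\in\cT_{1/2}$ and $\lambda=O(\log k)$. If $x\in\cT_0$ and $\lambda<\mu$, then $M=1$, and (2) follows from Lemma~\ref{lem:small} and \eqref{eq:Schwarz}.

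There remains the case where $x=\gamma x_{1/2}$ and $\lambda/\log k$ exceeds a large constant. Put
\[
h_+\coloneqq\sum_{i\ge0}a_it^i,\qquad h_-\coloneqq\sum_{i<0}a_it^i,\qquad h\coloneqq h_++h_-,\qquad W\coloneqq t(h_+'h_--h_+h_-'),
\]
and write $|\cdot|_s$ for $\|\cdot\|_{p^{-s}}$. By \eqref{eq:a},
\[
|h_+|_s\lesssim p^{-\lambda s},\qquad |h_-|_s\lesssim p^{-\lambda(1-s)},\qquad |W|_s\lesssim p^{-\lambda}\qquad(0<s<1).
\]
Comparing \eqref{eq:goal} with \eqref{eq:a} at $s=1/4$ and $s=3/4$, we find indices $\lambda+O(\log k)$ and $-\lambda+O(\log k)$ that make the first two bounds sharp for all $s$.

For $s\neq1/2$ close to $1/2$, each $h_\pm$ has a single dominant term. By \eqref{eq:a}, its index is $i_\pm=\pm\lambda+O(\log k)$. The Laurent series of $W/(h_+h_-)$ there has constant term $i_+-i_-$, which is an integer between $1$ and $k$. Hence $|W|_s\ge k^{-1}|h_+h_-|_s$, and in the limit $|W|_{1/2}\gtrsim p^{-\lambda}$.

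By convexity, the slopes of $\log_p|W|_s$ at $s=1/2$ are $O(\log k)$. So $W$ has $O(\log k)$ zeros on this circle, and $\sup_D|W|\gtrsim p^{-\lambda}$. Since $W=t(h_+'h-h_+h')$, it follows that $\sup_D|h|\gtrsim p^{-\lambda/2}\gtrsim|h|_{1/2}$. Now \eqref{eq:Schwarz} gives (2), and Theorem~\ref{thm:main} is proved. \qed

\section{Applications}\label{sec:app}

\subsection{A Rohrlich formula for the $\cL$-invariant}

Rohrlich's formula evaluates the divisor sum of the Kronecker limit function. Taking the distance function $\delta$ instead, we recover $\lambda$ from the zeros over any one edge.

\begin{corollary}\label{cor:L}
Let $f$ be an $\cL$-eigenform of weight $k$ on $\Gamma$, and let $e$ be an edge of $\cT$. Then
\[
\sum_{\red z\in e}\ord_z(f)\,\delta(\red z)=\min\bigl\{\max\{-\ord_p\cL,0\},\mu\bigr\}+O_\Gamma(\log k).
\]
The number of zeros of $f$ over the middle half of $e$ is $2\lambda+O_\Gamma(\log k)$.
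\end{corollary}

\begin{proof}
For the first claim, take $\psi$ in \eqref{eq:local} to be $\delta$ on $e$ and $0$ elsewhere. For the second, bound the indicator function of the middle half from above and below by piecewise affine functions that are supported on $e$ and equal $1$ at its midpoint.
\end{proof}

\subsection{Limit distribution of the zeros}

Let $X$ be the Berkovich curve associated with $\Gamma\backslash\Omega$. It contains $\Gamma\backslash\cT$ and retracts onto it. Let $\nu_f$, $\nu_0$, $\nu_{1/2}$ be the probability measures on $X$ proportional to the divisor of $f$, to $\Gamma\backslash\cT_0$, and to $\Gamma\backslash\cT_{1/2}$, in each case with the weights $1/\omega$.

\begin{corollary}\label{cor:limit}
Consider a sequence of $\cL$-eigenforms on $\Gamma$, with $\cL$ varying and $k\to\infty$. The measures $\nu_f$ converge weakly if and only if $\lambda/\mu$ has a limit $\tau$. In that case
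\[
\nu_f\longrightarrow(1-\tau)\nu_0+\tau\nu_{1/2}.
\]
\end{corollary}

\begin{remark}
The measure $\nu_0$ is the normalized curvature of the norm $\|\cdot\|_x$, so it is the analogue of the hyperbolic measure. The literal analogue of the theorem of Rudnick and Holowinsky--Soundararajan therefore holds exactly when $\lambda=o(k)$. The conjecture of Bergdall--Pollack~\cite{BP} predicts that $\tau$ is uniformly distributed, so that this case is exceptional.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
Suppose that $\lambda/\mu\to\tau$, and let $\nu$ be a weak cluster point of the $\nu_f$. The complement of $\Gamma\backslash\cT$ is covered by images of open discs, each contained in a closed disc of $\Omega$. By Theorem~\ref{thm:main}(2), these images have $\nu$-measure zero. Since $\nu$ is a Radon measure, it is supported on $\Gamma\backslash\cT$. Counting half-edges gives $2\sum_{\Gamma\backslash\cT_{1/2}}\omega_x^{-1}=(p+1)\sum_{\Gamma\backslash\cT_0}\omega_x^{-1}$, so Theorem~\ref{thm:main}(1) identifies $\nu$ with the stated measure. The converse holds because different $\tau$ give different measures.
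\end{proof}

\subsection{Non-vanishing of $\cL$-invariants}

The $\cL$-invariant of a newform is expected never to vanish. For elliptic curves over $\Q$ this is the theorem of Barr\'e-Sirieix--Diaz--Gramain--Philibert~\cite{BDGP}. In higher weight, the number of newforms has order $k$, and we obtain the following.

\begin{corollary}\label{cor:nonvanishing}
Let $N$ be as in Example~\ref{ex}. For every $\cL\in\C_p$, the number of newforms in $S_k(\Gamma_0(N))$ whose $\cL$-invariant at $p$ equals $\cL$ is $O_N(\log k)$, uniformly in $\cL$. In particular, all but $O_N(\log k)$ of the newforms have nonzero $\cL$-invariant.
\end{corollary}

\begin{proof}
Fix $\chi$ and a point $\zeta\in\Omega$. The $\cL$-eigenforms with character $\chi$, together with $0$, form a vector space. If its dimension is $d>0$, some nonzero element vanishes to order at least $d-1$ at $\zeta$. So $d=O(\log k)$ by Theorem~\ref{thm:main}(2). Distinct newforms give linearly independent functions on $\Omega$, and only two characters $\chi$ occur.
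\end{proof}

\subsection{Zeros at CM points}

The divisor of a Borcherds product consists of CM points. The divisor of an eigenform contains very few of them.

\begin{corollary}\label{cor:CM}
Let $K$ be a finite extension of $\Q_p$. Modulo $\Gamma$ and with multiplicity, an $\cL$-eigenform of weight $k$ has $O_{\Gamma,K}(\log k)$ zeros in $K$. In the situation of Example~\ref{ex}, it has $O_N(\log k)$ zeros at CM points of all discriminants together.
\end{corollary}

\begin{proof}
The points of $K$ over a closed edge form a compact set. Hence $\Omega\cap K$ is covered by the $\Gamma$-translates of finitely many closed discs in $\Omega$, and Theorem~\ref{thm:main}(2) applies. A CM point is fixed by a nontrivial element of $\PGL_2(\Q_p)$, so it lies in the compositum of the finitely many quadratic extensions of $\Q_p$.
\end{proof}

\end{document}
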